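\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\title{On the algebraicity of proper holomorphic maps\\
between semialgebraic domains of $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We prove that a proper holomorphic map between
bounded semialgebraic domains of $\C^n$, $n\geq2$, is algebraic, of degree
bounded in terms of the two domains, as soon as the boundary of the source
has one smooth, holomorphically nondegenerate point. No pseudoconvexity is
assumed, and no regularity of the map or of the rest of the boundaries. It
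follows that the automorphism group of such a domain is a Nash group and that
its proper self-maps are automorphisms.

\medskip
\noindent{\bf Sur l'alg\'ebricit\'e des applications holomorphes propres
entre domaines semi-alg\'ebriques de $\C^n$}

\smallskip
\noindent{\bf R\'esum\'e.} Toute application holomorphe propre entre domaines
semi-alg\'ebriques born\'es de $\C^n$, $n\geq2$, est alg\'ebrique, de degr\'e
born\'e, d\`es que le bord de la source poss\`ede un point lisse
holomorphiquement non d\'eg\'en\'er\'e. Les applications propres d'un tel
domaine dans lui-m\^eme sont donc des automorphismes, et forment un groupe de
Nash.

\section{Introduction}

A domain of $\C^n$ is {\sl semialgebraic} if it is described by finitely many
real polynomial equations and inequalities ({\it cf.}~\cite{BCR98}), and a
holomorphic map is {\sl algebraic} if its graph lies in a complex algebraic
set of the same dimension. In one variable, a biholomorphism between
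semialgebraic domains may well be transcendental, like the Riemann map of a
square. In several variables the situation is more rigid. S.~Webster
\cite{We77} proved that local biholomorphisms between Levi nondegenerate real
algebraic hypersurfaces are algebraic, and M.S.~Baouendi and L.P.~Rothschild
\cite{BR95} showed that the exact condition is holomorphic nondegeneracy.

These theorems apply to a map between domains only once it is known to extend
across the boundary. Such an extension was obtained by K.~Diederich and
J.E.~Forn\ae ss \cite{DF88} for smooth algebraic boundaries (see also
\cite{CP01} for rigid polynomial domains), and by D.~Zaitsev \cite{Za98} for
certain domains of polyhedral type. But a general semialgebraic boundary has
corners, cusps, slits and Levi-flat parts, and to our knowledge the problem
has remained open for such domains, even for automorphisms. Thus Zaitsev
\cite{Za95} proved that the {\sl algebraic} automorphisms of a bounded
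semialgebraic domain with a Levi nondegenerate boundary point form a Nash
group, and obtained this conclusion for the full automorphism group in the
smooth and polyhedral cases \cite{Za95,Za98}. In another direction, the
recent preprint \cite{OA26} shows that a bounded semialgebraic domain with a
compact quotient is symmetric, answering a question of \cite{KP12}. No
quotient is assumed here.

In this Note we solve the problem for arbitrary bounded semialgebraic
domains, under the condition of \cite{BR95} at a single boundary point. The
guiding idea is that of H.~Gaussier and J.~Merker \cite{GM03}: the local
equivalences of a nondegenerate algebraic CR manifold form one algebraic
family, parametrized by jets, and this gives obstructions to
algebraizability. We make it global by showing that every proper map extends
across some nondegenerate point, and hence belongs to such a family.

\section{Statement of the results}

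Let $D\subset\C^n$ be a domain, $n\geq2$. A {\sl face} of $D$ is a connected
real analytic hypersurface of the form $M=U\cap\partial D$, with $U$ open.
After shrinking $U$ we may write $M=\{r=0\}$, where $dr\neq0$ and where
$\Omega=\{r<0\}$ is connected and contained in $D$. We call $\Omega$ an
{\sl inner side} of $M$. Both sides may be inner. The face is {\sl algebraic}
if a nonzero real polynomial vanishes on it. If $D$ is semialgebraic, there
is a closed semialgebraic set $\Sigma\subset\partial D$ of real dimension at
most $2n-2$ such that $\partial D\setminus\Sigma$ is a finite union of
algebraic faces, on each of which the Levi form has constant rank
({\it cf.}~\cite{BCR98}, Chapter~9).

A connected real analytic hypersurface $M$ is {\sl holomorphically
nondegenerate} if no nonzero germ of a vector field
$\sum a_j(z)\,\partial/\partial z_j$ with holomorphic coefficients is tangent
to $M$. It suffices to check this at one point. In that case
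(\cite{BER99a}, Chapter~11), on a dense open subset of $M$ the Levi form is
not zero and
\begin{equation}\label{fnd}
{\rm Span}\,\{\overline L^{\beta}r_z:\ |\beta|\leq n-1\}=\C^n,
\end{equation}
where $\overline L_1,\dots,\overline L_{n-1}$ is a basis of $T^{(0,1)}M$ and
$r_z$ is the holomorphic gradient of $r$. A holomorphic map $f:D\to\C^n$ is
{\sl algebraic of degree at most $N$} if its graph lies in an irreducible
algebraic subset of $\C^{2n}$ of dimension $n$ and degree at most $N$.

\begin{theorem}\label{th1}
Let $D\subset\C^n$ be a bounded domain with a holomorphically nondegenerate
face $M$, let $D'\subset\C^n$ be a bounded semialgebraic domain, and let
$f:D\to D'$ be a proper holomorphic map.

\noindent{\bf (a)} At a dense set of points of $M$, the map $f$ extends from
an inner side to a local biholomorphism which sends $M$ into a face of $D'$.

\noindent{\bf (b)} If $M$ is algebraic, in particular if $D$ is
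semialgebraic, then $f$ is algebraic of degree at most $N$. The integer $N$
depends only on $n$ and on the degrees of two nonzero real polynomials
vanishing on $M$ and on $\partial D'$ respectively.
\end{theorem}

An {\sl affine Nash group} is a semialgebraic analytic submanifold of a
Euclidean space whose group operations are {\sl Nash}, that is, analytic and
semialgebraic. The second result is a global counterpart of Theorem~1 of
\cite{GM03}.

\begin{theorem}\label{th2}
Let $D\subset\C^n$ be a bounded semialgebraic domain with a holomorphically
nondegenerate face.

\noindent{\bf (a)} Every proper holomorphic map $D\to D$ is an automorphism.

\noindent{\bf (b)} The Lie group $\Aut(D)$ is an affine Nash group and its
action on $D$ is Nash. In particular it has finitely many connected
components.
\end{theorem}

Statements of type (a) are classical for the ball \cite{Al77}, for smooth
pseudoconvex real analytic domains \cite{BB82} and for irreducible symmetric
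domains \cite{HN84}.

For $n=2$, the hypothesis only says that some face is not Levi-flat. In every
dimension it holds when the semialgebraic boundary $\partial D$ is of class
$C^1$. Indeed, the Gauss map then sends the points of $\partial D$ having a
supporting hyperplane onto the sphere, so that one of them is a strictly
convex point of a face, by Sard's theorem.

The hypothesis cannot be weakened. Near a generic point, a holomorphically
degenerate hypersurface is a product $M_0\times\C$. A product
$D_0\times\Delta$ with the unit disc has the proper self-map
$(z,w)\mapsto(z,w^2)$, and a transcendental biholomorphism onto the product
of $D_0$ with a square. We do not decide whether $\Aut(D)$ still has finitely
many components when all the faces of $D$ are degenerate.

The two theorems give obstructions to the global algebraizability of a
domain:

\begin{corollary}\label{cor1}
{\bf (a)} A bounded domain with a holomorphically nondegenerate face which is
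nowhere locally algebraizable has no proper holomorphic map onto a bounded
semialgebraic domain of $\C^n$. The same conclusion holds for
$\{{\rm Im}\,w>\exp(z\bar z)\}\subset\C^2$.

{\bf (b)} The domain $\{(z,w)\in(\C^*)^2:\ \log|w|+(\log|z|)^2<0\}$ is
biholomorphic to a bounded domain, and its boundary in $(\C^*)^2$ is
everywhere locally algebraizable. It is biholomorphic to no bounded
semialgebraic domain.
\end{corollary}

When the face is everywhere Levi degenerate, Theorem~\ref{th1} rests on the
following local reflection principle, in which the map is not assumed to be
continuous up to the boundary:

\begin{theorem}\label{th3}
Let $M=\{r=0\}$ be a holomorphically nondegenerate real analytic hypersurface
in an open set $U\subset\C^n$, whose Levi form is degenerate at every point,
and assume $\Omega=\{r<0\}$ connected. Let $f:\Omega\to\C^n$ be a bounded
holomorphic map whose Jacobian is not identically zero. Suppose that
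$P(f,\bar f)$ tends to $0$ at every point of $M$, for some nonzero real
polynomial $P$. Then $f$ extends holomorphically across a dense open subset
of $M$.
\end{theorem}

\section{Proof of Theorem~\ref{th3}}

Taking boundary values along the complex submanifolds of a boundary goes back
to \cite{RS60} and \cite{HN84}. The idea of recovering $f(z)$ from the images
of the submanifolds through $z$ is used by N.~Mok and I-H.~Tsai \cite{MT92}
for symmetric domains.

It suffices to find one point of extension, since $U$ may be replaced by any
small ball centred on $M$. Write $P(y,\bar y)=\langle v(y),v(y)\rangle$,
where $v:\C^n\to E$ lists the monomials of degree at most $\deg P$ and
$\langle\,,\rangle$ is a Hermitian form, of any signature, on the vector
space $E$. A subspace of $E$ is {\sl isotropic} if this form vanishes on it.

\begin{proposition}\label{pr1}
There exist a ball $U_1$ centred on $M$, with $\Omega\cap U_1$ connected, and
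a holomorphic subbundle $W$ of $U_1\times E$, such that $v(f(z))\in W(z)$ for
$z\in\Omega\cap U_1$ and $W(z)$ is isotropic for $z\in M\cap U_1$.
\end{proposition}

\begin{proof}
We may assume that the kernel of the Levi form has constant dimension
$m\geq1$. It is then tangent to a real analytic foliation of $M$ by complex
submanifolds \cite{Fr74}. In suitable linear coordinates the leaves are
graphs over the last $m$ variables. So $M$ has a real analytic
parametrization
\begin{equation}\label{leaves}
\Psi(\xi,\zeta)=(\Psi'(\xi,\zeta),\zeta),\qquad
\xi\in\R^{2n-1-2m},\quad\zeta\in\C^m,
\end{equation}
defined near $0$ and holomorphic in $\zeta$. We choose $\xi_1$ so that
$i\,\partial\Psi/\partial\xi_1$ is transverse to $M$ and points into
$\Omega$.

Now let $\xi$ be complex. Since $TM$ spans $\C^n$ over $\C$, the map $\Psi$
becomes a holomorphic submersion. We identify a neighbourhood of $0$ in the
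$(\xi,\zeta)$-space with a product of balls $U\times B$, in such a way that
$\Psi$ is the projection $(z,b)\mapsto z$. We take $U$ so small that every
point of $M\cap U$ is the image of a point of $U\times B$ with $\xi$ real.
The symbol $\partial_\zeta$ always denotes differentiation with $\xi$ fixed.

Put $\Theta=v\circ f\circ\Psi$ on $\Omega\times B$. Let $k$ be the largest
integer for which some product
$$
\omega=\partial_\zeta^{\beta_1}\Theta\wedge\dots\wedge
\partial_\zeta^{\beta_k}\Theta
$$
is not identically zero. Where $\omega\neq0$, it defines a $k$-plane
$V\subset E$ which contains all the vectors $\partial_\zeta^\beta\Theta$,
including $\Theta$. Hence $\partial_{\zeta_1}\omega$ is proportional to
$\omega$, and the meromorphic map $V$ into the Grassmannian is locally
independent of $\zeta_1$.

\smallskip
{\it Construction of $W$.} The function $\partial_{\zeta_1}(r\circ\Psi)$ does
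not vanish identically on $M\times B$. Otherwise, for fixed $b$, the nonzero
holomorphic vector field $z\mapsto(\partial_{\zeta_1}\Psi)(z,b)$ would be
tangent to $M$. So there is a point of $M\times B$ near which the
$\zeta_1$-lines cross $M\times B$ transversally. Being constant along these
lines on the side $\Omega\times B$, the map $V$ extends meromorphically to a
full neighbourhood of this point. A real hypersurface is not contained in a
proper complex analytic subset. After moving the point slightly in
$M\times B$, we may therefore assume that $V$ is a holomorphic subbundle over
a product of balls $U_1\times B_1$, with $U_1$ centred on $M$.

Among the finite subsets $\{b_1,\dots,b_l\}$ of $B_1$, choose one for which
the generic dimension of
$$
W(z)=V(z,b_1)\cap\dots\cap V(z,b_l),\qquad z\in U_1,
$$
is smallest. Replacing $U_1$ by a smaller ball centred on $M$, we may assume
that $W$ is a holomorphic subbundle and that $\Omega\cap U_1$ is connected.
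Clearly $v(f(z))\in W(z)$ on $\Omega\cap U_1$. By minimality,
$W(z)\subset V(z,b)$ on $U_1\times B_1$. Thus every holomorphic section
$\sigma$ of $W$ satisfies
\begin{equation}\label{wedge}
\sigma(z)\wedge\omega(z,b)\equiv0
\end{equation}
on $(\Omega\cap U_1)\times B_1$, and therefore on the whole connected set
$(\Omega\cap U_1)\times B$.

\smallskip
{\it Isotropy.} We work near a point with $\xi$ real lying over $M\cap U_1$.
Let $\xi_1$ vary in a small upper half-disc, let
$\xi''=(\xi_2,\xi_3,\dots)$ stay real, and let $\zeta$ vary in a small
polydisc. Then $\Psi(\xi,\zeta)\in\Omega$, because $r\circ\Psi$ vanishes for
real $\xi_1$ and decreases in ${\rm Im}\,\xi_1$. These points form a generic
real submanifold of $\Omega\times B$. So for a dense set of pairs
$(\xi'',\zeta^0)$, the function $\xi_1\mapsto\omega(\xi_1,\xi'',\zeta^0)$ is
not identically zero. Fix such a pair.

By Cauchy's inequalities, each
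$\partial_\zeta^\beta\Theta(\cdot,\xi'',\zeta^0)$ is bounded on the
half-disc. By the theorems of Fatou and Riesz, for almost every real $\xi_1$
all the vectors $\partial_\zeta^\beta\Theta(\xi_1+is,\xi'',\zeta^0)$ converge
as $s\downarrow0$, and the limit $\omega^*$ of $\omega$ is not zero. The
bounded maps $\Theta(\xi_1+is,\xi'',\cdot)$ then converge to a holomorphic
map $\Theta^*(\zeta)$, and the hypothesis on $P$ gives
$\langle\Theta^*,\Theta^*\rangle\equiv0$. Differentiating in $\zeta$ and
$\bar\zeta$, we get
$\langle\partial_\zeta^\beta\Theta^*,\partial_\zeta^\gamma\Theta^*\rangle=0$
for all $\beta,\gamma$. Hence the $k$-plane defined by $\omega^*$ is
isotropic. Passing to the limit in \eqref{wedge}, we see that it contains
$W(z)$ for $z=\Psi(\xi,\zeta^0)$. These points $z$ are dense in $M\cap U_1$,
and we conclude by continuity.
\end{proof}

Extend $v$ to the Veronese embedding of $\PP^n$. The set
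$\{(z,y)\in U_1\times\PP^n:\ v(y)\in W(z)\}$ is analytic. Let $A$ be an
irreducible component containing the graph of $f$ over $\Omega\cap U_1$, put
$\dim A=n+e$, and let $\pi_1,\pi_2$ be its two projections. Both have generic
rank $n$, and $\pi_1$ is proper, hence onto. Let $A_1\subset A$ be the proper
analytic subset formed by the singular points, the points at infinity, and
the points where $\pi_1$ or $\pi_2$ is not a submersion. The set $T$ of
points $z$ over which the fibre of $A_1$ is nonempty and of dimension at
least $e$ is a proper analytic subset of $U_1$. All fibres of $A$ have
dimension at least $e$. So there is a point $a\in A\setminus A_1$ over any
point of $M\setminus T$.

Near $a$, the set $H=\pi_1^{-1}(M)$ is a real hypersurface of $A$, and
Proposition~\ref{pr1} gives $\pi_2(H)\subset\{P=0\}$. Hence $\pi_2|_H$ is
nowhere a submersion, which means that $\ker d\pi_2\subset TH$ along $H$. Let
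$X$ be a holomorphic section of $\ker d\pi_2$ near $a$, and let $\sigma$ be a
holomorphic section of $\pi_1$ through $a$. Then $d\pi_1(X\circ\sigma)$ is a
holomorphic vector field tangent to $M$, so it is zero. Thus $X(a)$ is killed
by both projections, and $X(a)=0$. This proves that $e=0$.

Consequently $T=\pi_1(A_1)$, and $A$ is a finite unramified covering of
$U_1\setminus T$ with no points at infinity. Near a point of $M\setminus T$
it is a disjoint union of graphs of holomorphic maps, one of which coincides
with $f$ on $\Omega$. \qed

\section{Proof of Theorem~\ref{th1}}

Let $P\not\equiv0$ be a real polynomial vanishing on $\partial D'$, and let
$\Sigma\subset\partial D'$ be as in Section~2. For (a), it suffices to show
that $f$ extends holomorphically from an inner side $\Omega$ across one point
of any given open piece of $M$. Indeed, the extension sends $M$ into
$\partial D'$ by properness, and its Jacobian is not identically zero. At a
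generic nearby point of $M$ it is therefore a local biholomorphism with value
outside $\Sigma$.

We may assume that the Levi form of $r$ has constant rank and signature. If
it has a negative eigenvalue, every holomorphic function on $\Omega$ extends
across $M$, by Levi's theorem. If it is degenerate, Theorem~\ref{th3}
applies. There remains the case in which $r$ can be taken strictly
plurisubharmonic on $U$.

Choose balls $B_0\Subset B_1\Subset B_2\Subset U$ with a common centre on
$M$. For $j=0,1$, let $\kappa_j\geq0$ be a smooth function equal to $0$ near
$\overline B_j$ and to $1$ outside $B_{j+1}$. Take $\varepsilon>0$ so small
that $r-\varepsilon\kappa_j$ is plurisubharmonic, and put
$$
\varphi_j=\max(r-\varepsilon\kappa_j,-\varepsilon)\ \text{ on }\Omega,\qquad
\varphi_j=-\varepsilon\ \text{ on }D\setminus\Omega,\qquad
u_j(y)=\max_{f(z)=y}\varphi_j(z).
$$
The functions $\varphi_j$ are continuous, negative and plurisubharmonic on
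$D$. So are the $u_j$ on $D'$, since $f$ is a finite branched covering.
Moreover $u_0=-\varepsilon$ outside $f(\Omega\cap B_1)$, and
$u_0(y_0)>-\varepsilon$ at some point $y_0$.

\begin{proposition}\label{pr2}
There exist a point $q\in\partial D'\setminus\Sigma$, a strictly pseudoconvex
inner side $\Omega'$ at $q$, and points $z_\nu\in\Omega\cap B_1$, such that
$f(z_\nu)\in\Omega'$ and $f(z_\nu)\to q$.
\end{proposition}

\begin{proof}
Suppose not. Consider the projection $\partial D'\to\PP^{n-1}$ from $y_0$.
Since $\dim_\R\Sigma\leq2n-2$, and by Sard's theorem, a generic complex line
$\ell$ through $y_0$ meets $\Sigma$ in a finite set and is transverse to
$\partial D'\setminus\Sigma$. We shall show that $u_0|_{\ell\cap D'}$ tends
to $-\varepsilon$ at every point $q$ of
$\ell\cap\partial D'\setminus\Sigma$. The maximum principle for bounded
subharmonic functions allows finitely many exceptional boundary points. It
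will give $u_0(y_0)\leq-\varepsilon$, a contradiction.

Let $M'=\{r'=0\}$ be the face through $q$ and $\Omega'=\{r'<0\}$ an inner
side. If $\Omega'$ is strictly pseudoconvex, then $u_0=-\varepsilon$ on
$\Omega'$ near $q$, by our assumption. Otherwise, parametrize $\ell$ near $q$
by a holomorphic chart $\gamma(t)$ in which $M'$ is the real axis and
$\Omega'$ is an upper half-disc $\Delta^+$. Call a real number $t$ {\sl bad}
if there are $s_\nu\downarrow0$ and $z_\nu\in\Omega\cap B_1$ with
$f(z_\nu)=\gamma(t+is_\nu)$. By properness we may then assume that
$z_\nu\to a\in M\cap\overline B_1$.

It suffices to prove that the bad numbers near $0$ form a null set. For then
the bounded, nonnegative subharmonic function $u_0\circ\gamma+\varepsilon$
has vertical limit $0$ almost everywhere on an interval. Comparison with a
Poisson integral shows that it tends to $0$ at every point of this interval.

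\smallskip
{\it First case: the Levi form of $r'$ has a negative eigenvalue.} Let $t$ be
bad. There is a small analytic disc $\psi:\overline\Delta\to\C^n$ with
$\psi(0)=\gamma(t)$ and $r'(\psi(\tau))\leq-c|\tau|^2$, $c>0$. For large
$\nu$, the discs $\psi+\gamma(t+is_\nu)-\gamma(t)$ lie in $\Omega'$. Their
boundaries stay in a compact subset of $\Omega'$, on which $u_1$ is at most a
negative constant. At their centres, however,
$u_1\geq\varphi_1(z_\nu)\to0$. This contradicts the maximum principle, so
there are no bad numbers.

\smallskip
{\it Second case: the Levi form of $r'$ is degenerate.} Parametrize the
leaves of $M'$ through the points $\gamma(t)$ as in \eqref{leaves}, and
complexify $t$. After shrinking, we obtain a holomorphic map $\psi(t,\tau)$,
injective in $\tau\in\Delta$, with
$$
\psi(t,0)=\gamma(t),\qquad
\psi(t,\Delta)\subset M'\ \text{ for real }t,\qquad
\psi(\Delta^+\times\Delta)\subset\Omega'.
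$$
The last inclusion follows from the transversality of $\ell$. For a linear
form $\lambda$ on $\C^n$, put
$$
R(t)=\prod\,\bigl(\lambda(z)-\lambda(z')\bigr),\qquad t\in\Delta^+,
$$
where $z$ runs over $f^{-1}(\psi(t,0))$ and $z'$ over $f^{-1}(\psi(t,1/2))$,
with multiplicities. This is a bounded holomorphic function. The two fibres
are disjoint, so we can choose $\lambda$ with $R\not\equiv0$. Then $R$ has a
nonzero vertical limit almost everywhere.

Let $t$ be bad. The maps $\tau\mapsto f^{-1}(\psi(t+is_\nu,\tau))$ are
uniformly bounded holomorphic maps from $\Delta$ to a symmetric power of
$\C^n$, so a subsequence converges. The graph of the limit is an analytic
curve in $\Delta\times\C^n$, finite over $\Delta$. It passes through $(0,a)$,
and it lies in $\Delta\times\partial D$ because
$\psi(t,\Delta)\subset\partial D'$. Near $a$ we have $\partial D=M$, which
contains no complex curve. Hence the graph contains $\Delta\times\{a\}$. Thus
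$a$ belongs to the limits of both fibres, and $R(t+is_\nu)\to0$ along the
subsequence. The bad numbers therefore form a null set.
\end{proof}

We finish the proof of (a) by a standard localization argument, as in
\cite{FR87}. Let $q$, $\Omega'$ and $z_\nu\to a\in M\cap\overline B_1$ be
given by Proposition~\ref{pr2}. Write $\Omega'=\{r'<0\}$ with $r'$ strictly
plurisubharmonic on a ball $U'$ centred at $q$. Let $\delta$ be the distance
to $M$, and let $c,C$ denote positive constants.

Suppose that $z\in\Omega$ is close to $a$ and that $f(z)\in\Omega'$ is close
to $q$. Hopf's lemma for $u_1$ gives
$$
c\,|r'(f(z))|\leq-u_1(f(z))\leq-\varphi_1(z)=|r(z)|\leq C\delta(z).
$$
For a unit vector $X$, consider the disc $g(\tau)=f(z+\tau\delta(z)X)$,
$\tau\in\Delta$. Since $D'$ is bounded, there is $\tau_1>0$, independent of
$z$ and $X$, such that $g(\tau)$ stays in $U'$, hence in $\Omega'$, for
$|\tau|\leq\tau_1$. For small $c$, the function $r'\circ g-c|g-g(0)|^2$ is
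subharmonic there. The mean value inequality gives
$c\,\tau_1^2|g'(0)|^2\leq|r'(g(0))|$. So there are balls $U_a$ and $U_q$,
centred at $a$ and $q$, such that
\begin{equation}\label{holder}
|df(z)|\leq C\,\delta(z)^{-1/2}\qquad
\text{if }z\in\Omega\cap U_a\text{ and }f(z)\in\Omega'\cap U_q.
\end{equation}

For small $\eta$, any two points of $\Omega$ within distance $\eta$ of $a$
are joined in $\Omega\cap U_a$ by a path along which
$\int\delta^{-1/2}\leq C\sqrt\eta$. Start such a path at $z_\nu$, with $\nu$
large. Its image lies in $D'$, so it cannot cross $\{r'=0\}$, and by
\eqref{holder} it is too short to reach $\partial U_q$. Hence the estimate
\eqref{holder} holds at all points of $\Omega$ near $a$. It follows that $f$
extends continuously to $M$ near $a$, with values in $\{r'=0\}$. Finally, a
continuous CR map between strictly pseudoconvex real analytic hypersurfaces
of $\C^n$ extends holomorphically (\cite{PT90}; see also \cite{DP03}). This
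proves (a).

\medskip
For (b), we use the algebraic parametrization by jets
({\it cf.}~\cite{We77,BER99b,GM03}), keeping track of degrees. Let $\rho$ be
a nonzero real polynomial of least degree vanishing on $M$. Replace $P$ by
one of least degree vanishing on the face given by (a). By (a) and the
minimality of the degrees, there is a point $p\in M$ at which $f$ is a local
biholomorphism, $d\rho(p)\neq0$, $dP(f(p))\neq0$, the Levi form is not zero,
and \eqref{fnd} holds. Near $(p,\bar p)$ we have
\begin{equation}\label{basic}
P(f(z),\bar f(\chi))\equiv h(z,\chi)\,\rho(z,\chi),\qquad h(p,\bar p)\neq0.
\end{equation}
Put $Q_z=\{\chi:\rho(z,\chi)=0\}$. On $Q_p$, differentiation of \eqref{basic}
gives $P_y(f(p),\bar f(\chi))\,f'(p)=h\,\rho_z(p,\chi)$. By \eqref{fnd}, the
derivatives of order at most $n-1$ at $\bar p$ of the map
\begin{equation}\label{grad}
Q_p\ni\chi\longmapsto P_y(f(p),\bar f(\chi))
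\end{equation}
span $\C^n$.

Assume $\rho_{\chi_n}\neq0$, and let
$L_j=\rho_{\chi_n}\partial_{\chi_j}-\rho_{\chi_j}\partial_{\chi_n}$ for
$j<n$. For $|\beta|\leq n-1$, write
$L^\beta[P(y,\bar f(\chi))]=S_\beta(y,z,\chi,j^{n-1}\bar f(\chi))$. The
$S_\beta$ are polynomials whose degrees are bounded in terms of $n$,
$\deg\rho$ and $\deg P$. They vanish when $y=f(z)$ and $\rho(z,\chi)=0$. By
the spanning property, there is a set $I$ of $n$ multi-indices for which
their gradients in $y$ are independent at the base point. After conjugation,
\begin{equation}\label{refl}
\bar S_\beta\bigl(\bar f(\chi),\chi,a,j^{n-1}f(a)\bigr)=0\qquad
\text{for }\chi\in Q_a,\ \beta\in I,
\end{equation}
and for $(a,\chi)$ near $(p,\bar p)$ this system has an invertible Jacobian
with respect to its first argument.

Choose $\chi^1_0,\dots,\chi^n_0\in Q_p$ near $\bar p$ at which the vectors
\eqref{grad} are independent. The Levi form at $p$ is not zero, so the map
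$a\mapsto[\rho_\chi(a,\chi_0^i)]\in\PP^{n-1}$ has nonzero differential at
$p$ along the hypersurface $\{\rho(a,\chi^i_0)=0\}$. Hence there are points
$a^i$ near $p$ such that $Q_{a^i}$ meets $Q_p$ transversally at $\chi^i_0$.
Let $\Pi_i$ be an affine $2$-plane through $\chi^i_0$ transverse to
$Q_{a^i}\cap Q_p$. Consider the following system in the unknowns
$\chi^i,w^i,y\in\C^n$, $1\leq i\leq n$:
\begin{equation}\label{system}
\left\{
\begin{aligned}
&\chi^i\in\Pi_i,\qquad\rho(a^i,\chi^i)=\rho(z,\chi^i)=0,\\
&\bar S_\beta\bigl(w^i,\chi^i,a^i,j^{n-1}f(a^i)\bigr)=0,\qquad\beta\in I,\\
&P(y,w^i)=0.
\end{aligned}
\right.
\end{equation}
The first line defines holomorphic maps $\chi^i(z)$ with
$\chi^i(p)=\chi^i_0$. By \eqref{refl} and \eqref{basic}, the other two lines
are satisfied by $w^i=\bar f(\chi^i(z))$ and $y=f(z)$. At $z=p$, the Jacobian
of \eqref{system} with respect to the unknowns is block triangular and
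invertible.

The jets $j^{n-1}f(a^i)$ are constants. So this solution parametrizes an open
piece of an $n$-dimensional component of an algebraic set defined by
$2n^2+n$ equations of bounded degrees. By B\'ezout's inequality, the degree
of this component, and hence that of the closure of its projection to the
$(z,y)$-space, is at most some $N=N(n,\deg\rho,\deg P)$. This closure
contains the graph of $f$ over an open subset of $D$, and so over all of $D$
by the identity theorem. \qed

\section{Proofs of Theorem~\ref{th2} and Corollary~\ref{cor1}}

Let $N$ be given by Theorem~\ref{th1} for $D'=D$. The graph of any proper
self-map lies in an $n$-dimensional variety of degree at most $N$, whose
projection to the target is generically finite. So the multiplicity of the
map is at most $N$. If $f$ has multiplicity $d$, its $k$-th iterate has
multiplicity $d^k\leq N$ for every $k$. Hence $d=1$, which proves (a).

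For (b), let $g\in\Aut(D)$. Each component $g_j$ satisfies an irreducible
polynomial equation $F_j(z,g_j(z))=0$ of degree at most $N$. For any
$n$-tuple $F=(F_j(z,y_j))$ of polynomials of degree at most $N$, each
involving $y_j$, let $d_F(z)$ be the product of their leading coefficients
and discriminants with respect to the $y_j$. The sets
$$
Y_F=\{(z,y)\in D\times\C^n:\ d_F(z)\neq0,\ F_j(z,y_j)=0\text{ for all }j\}
$$
form a semialgebraic family. By Hardt's triviality theorem (\cite{BCR98},
Section~9.3), so do their connected components, and so do the closures of
these components in $D\times\C^n$.

For the tuple attached to $g$, the set $Y_F$ is a finite covering of the
connected dense open set $D\setminus\{d_F=0\}$, and $g$ gives a section of
it. The graph of $g$ is therefore one of these closures. Being the graph of a
complex differentiable bijection of $D$ is a first-order condition. By the
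Tarski--Seidenberg theorem, the graphs of the automorphisms of $D$ form a
semialgebraic family.

As in \cite{Za95}, fix $z_0\in D$ and put $\iota(g)=(g(z_0),g'(z_0))$. By
H.~Cartan's theorems, $\Aut(D)$ is a Lie group acting analytically on $D$,
and $\iota$ embeds it as a closed analytic submanifold $G$ of
$D\times{\rm GL}_n(\C)$. By the preceding paragraph, $G$ and the graph of the
action $G\times D\to D$ are semialgebraic. So are the graphs of the
multiplication and of the inversion, which are defined in terms of the
action. These maps are analytic, hence Nash. Finally, a semialgebraic set has
finitely many connected components. \qed

\medskip
The first assertion of Corollary~\ref{cor1}(a) follows from
Theorem~\ref{th1}(a), since the faces of $D'$ are algebraic. The domain
$\{{\rm Im}\,w>\exp(z\bar z)\}$ is contained in $\{{\rm Im}\,w>z\bar z\}$, so
a Cayley transform makes it bounded. Its boundary is strictly pseudoconvex,
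and is nowhere locally algebraizable by the theorem of X.~Huang, S.~Ji and
S.S.T.~Yau \cite{HJY01}.

The domain in (b) becomes bounded under the automorphism
$(z,w)\mapsto(zw,w)$ of $(\C^*)^2$. In logarithmic coordinates, its boundary
is the strictly pseudoconvex algebraic tube
${\rm Re}\,w+({\rm Re}\,z)^2=0$. If it were biholomorphic to a bounded
semialgebraic domain, that domain would have a Levi nondegenerate point on
some face, by Theorem~\ref{th1}(a). This contradicts Theorem~\ref{th2}(a),
because $(z,w)\mapsto(z^2,w^4)$ is a proper self-map of multiplicity $8$.
\qed

\end{document}
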